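\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\EE{\mathbb E}
\def\PP{\mathbf P}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\def\one{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Coulomb gas and invariant measures]{Global dynamics and invariant measures for the infinite classical Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Newton's equations for the infinite Coulomb gas in dimension $d\ge2$, at any temperature. We construct a global solution for almost every initial configuration, with respect to any limit of periodic Gibbs measures. For extended charges in every dimension, and for point charges when $d\geq4$, this solution is unique in an explicit class, it is the limit of the finite volume dynamics, and it defines a measure preserving flow. We also prove that the long waves of the current oscillate at the plasma frequency.
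\end{abstract}
\maketitle

\section{Introduction}
Consider infinitely many particles of unit mass and unit charge in $\R^d$, $d\ge 2$, moving in a uniform neutralizing background of density one. This is the one-component plasma, or jellium. Let $g$ be the Coulomb kernel, $-\Delta g=\delta_0$. The charge of a particle is distributed according to a radial probability measure $\vartheta$. Either $\vartheta=\delta_0$ (\emph{point charges}), or $\vartheta$ has a bounded density with compact support (\emph{extended charges}). The pair potential is
$$
v=g*\eta,\qquad \eta=\vartheta*\vartheta .
$$
Fix $a\geq1$ such that $\eta$ is supported in $\{|x|\le a\}$, so that $v=g$ for $|x|\ge a$. The total force is not an absolutely convergent sum, and we sum it over spheres. Let $m$ be a smooth nonincreasing function equal to $1$ on $[0,a]$ and to $0$ on $[2a,\infty)$. Newton's equations are
\begin{equation}\label{newton}
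\dot x_i=p_i,\qquad \dot p_i=\lim_{R\to\infty}F_i^R,\qquad
F_i^R=-\sum_{j\ne i}m\Big(\frac{|x_i-x_j|}{R}\Big)\nabla v(x_i-x_j),
\end{equation}
where $R=1,2,4,\dots$ By symmetry, the background does not contribute to $F_i^R$.

For $\beta>0$, let $P_L$ be the Gibbs measure of $L^d$ particles on the torus of side $L$, seen as a law on periodic configurations in $\R^d$. These laws are tight. We call \emph{equilibrium state} any of their limit points as $L\to\infty$. Our main result is the following.

\begin{theorem}\label{thm1}
Let $d\ge2$, $\beta>0$, and let $P$ be an equilibrium state. For $P$-almost every initial configuration, \eqref{newton} has a solution defined for all $t\in\R$, which is tempered in the sense of Definition~\ref{tempered}. In particular
$$
|p_i(t)|\le C\big(\log(2+|t|+|x_i(t)|)\big)^{1/2},
$$
with $C$ independent of $i$ and $t$. If the charges are extended, or if $d\ge4$, there is no other tempered solution with the same initial configuration.
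\end{theorem}

\begin{remark}
Nothing is assumed about the temperature, the decay of correlations or the phase of the system (see \cite{Le,BL} for what is known about the phases). Local bounds on the data would not be enough: if the particles occupy the points of $\Z^d$ in a half-space, then $F_i^R$ diverges. Uniqueness holds in $\R^3$ for uniformly charged balls of arbitrarily small radius. For point charges in dimensions $2$ and $3$ we prove existence only, and uniqueness remains open.
\end{remark}

When uniqueness holds, the solutions define a flow which preserves $P$ and is the limit of the periodic dynamics (Theorem~\ref{thm2}). In all cases, the longitudinal part of the current oscillates without damping in the limit of long waves (Theorem~\ref{thm3}). Theorems~\ref{thm1} and~\ref{thm2} also hold for the two-component plasma (Theorem~\ref{thm4}).

The construction of the equilibrium dynamics of infinite classical systems goes back to Sinai \cite{Si} and Lanford \cite{La}. Singular potentials of infinite range are treated in \cite{MPP,PPT}, and nonequilibrium data in \cite{FD,CMP}. In these works the potential is integrable at infinity. For Coulomb forces, the only construction we know of is that of Marchioro and Pulvirenti \cite{MP} in dimension one. For $d\ge2$, the theory of time dependent correlations in plasmas \cite{BH,Ma} takes the existence of the dynamics for granted. The overdamped stochastic dynamics, which is a different problem, is constructed in \cite{OO}.

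Our proof follows the scheme used by Burq and Tzvetkov \cite{BT} for the wave equation, after Bourgain \cite{Bo1}. One approximates by Hamiltonian ODE's, uses the invariance of their Gibbs measures to turn static bounds into bounds at all times, at the cost of a logarithm, and passes to the limit with a local theory. The difficulty here is the long range of the force. We apply invariance to the local energies, and also to the field created by the charges at distance larger than $R$, which we show to be $O(R^{-1/2})$ in mean. The remaining force has Lipschitz constant $O(\log^2R)$. Since the equation is of second order, errors grow at most like $R^{C|t|}$, and this gives uniqueness on short time intervals.

Several ingredients are borrowed. A similar balance of powers of $R$ is used for the Schr\"odinger equation on the line in \cite{Bo2,BS}, and the gain due to the second order structure is familiar for the Vlasov--Poisson system \cite{Mi}. The averaging argument in Proposition~\ref{local} is Thoma's \cite{Th}. Section~\ref{sec.screen} uses the stress tensor as in \cite{LS}; much finer static estimates are known for confined gases \cite{AS}. Theorem~\ref{thm3} makes rigorous a prediction based on frequency moments \cite{BH,Ma}.

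\section{Reduction of the problem}
We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\psi_R=R^{-d}\psi(\cdot/R)$. Set $\sigma=0$ for point charges and $\sigma=1$ for extended charges. The potential $v$ is $C^2$ away from the origin. If $\sigma=1$ it is $C^2$ everywhere, because $\eta$ is radial and continuous.

Let $\chi$ be the smooth radial probability density such that $\int_{|y|>s}\chi=m(s)$. By Newton's theorem, for $R\ge1$ the function $v^R=v-g*\chi_R$ is supported in $\{|x|\le 2aR\}$, and
\begin{equation}\label{vR}
\nabla v^R(x)=m(|x|/R)\nabla v(x),\qquad |\nabla^kv^R(x)|\le C(\sigma+|x|)^{2-d-k},\quad k=1,2.
\end{equation}
We also need a nonnegative short range part of $v$. Set
$$
\kappa=\chi*\chi,\qquad u=v-v*\kappa=\eta*(g-g*\kappa),\qquad
\gamma(x)=(\sigma+|x|)^{1-d}\one_{|x|\le5a}.
$$
The function $g-g*\kappa$ is radially nonincreasing, positive for $|x|\le2a$, and zero for $|x|\ge4a$. Hence $u$ is nonnegative, integrable and supported in $\{|x|\le5a\}$, and
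\begin{equation}\label{u}
|\nabla u|\le C\gamma,\qquad 1+|v(x)|\le Cu(x)\quad\text{for }|x|\le1 .
\end{equation}

\begin{definition}\label{tempered}
Let $K\ge1$. We denote by $\cS_K$ the set of countable families of locally absolutely continuous curves $(x_i,p_i):\R\to\R^{2d}$, with $\dot x_i=p_i$, such that for all $i$, all $t$ and all $R=1,2,4,\dots$
\begin{gather}
|p_i(t)|^2+\sum_{\substack{j\ne i\\ |x_i(t)-x_j(t)|<1}}\big(1+|v(x_i(t)-x_j(t))|\big)\le K\log(2+|t|+|x_i(t)|),\label{Ta}\\
\int_\R\frac{|\dot p_i(t)-F_i^R(t)|}{\langle t\rangle^{2}\langle x_i(t)/R\rangle^{d+1}}\,dt\le KR^{-1/4}.\label{Tb}
\end{gather}
The elements of $\cS=\bigcup_K\cS_K$ are called tempered solutions.
\end{definition}

Summing \eqref{Tb} over $R$ shows that $F_i^R\to\dot p_i$ in $L^1_{loc}(\R)$ and almost everywhere. Thus tempered solutions solve \eqref{newton}. The set $\cS$ is invariant under time shifts. From \eqref{Ta} and Gronwall's lemma we get, for $|t|\le T$ and with $C=C(K,T)$,
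\begin{equation}\label{conseq}
|x_i(t)-x_i(0)|\le C\big(\log(2+|x_i(0)|)\big)^{1/2},\qquad
\#\{j:|x_j(t)-x|\le1\}\le C\log(2+|x|).
\end{equation}

Labels play no role. A \emph{configuration} is a point measure on $\R^d_x\times\R^d_p$ which is finite on the sets $\{|x|\le r\}$. A \emph{motion} is a point measure on $C(\R;\R^{2d})$ which is finite on the sets $\{|x(0)|\le r\}$. Both spaces are Polish for the convergence against bounded continuous functions supported in one of these sets (see \cite{Ka}). Motions converge if and only if, for all but countably many $r$, their curves with $|x(0)|\le r$ can be labelled so as to converge locally uniformly. We denote by $\pi_t$ the map sending a tempered solution to its configuration at time $t$. The map $\pi_0$ is defined and continuous on all motions.

\section{Approximating ODE and associated Gibbs measures}\label{sec.ode}
Let $L$ be a large integer, $\Lambda=\R^d/L\Z^d$ and $N=L^d$. Let $g_L$ be the solution of $-\Delta g_L=\delta_0-L^{-d}$ on $\Lambda$ with mean zero, and let $v_L=g_L*\eta$. We approximate \eqref{newton} by
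\begin{equation}\label{ode}
\dot x_i=p_i,\qquad\dot p_i=F_i:=-\nabla_{x_i}H,\qquad H=\sum_{1\le i<j\le N}v_L(x_i-x_j).
\end{equation}
The measure $P_L$ is the probability measure proportional to
$\exp(-\beta H-\frac\beta2\sum|p_i|^2)\,dx\,dp$. It is translation invariant, and the momenta are independent gaussians, independent of the positions. We write $\EE$ for its expectation. Objects on $\Lambda$ are identified with their periodic lifts to $\R^d$. Constants never depend on $L$.

\begin{proposition}\label{liouville}
The flow of \eqref{ode} is global and preserves $P_L$.
\end{proposition}
\begin{proof}
The potential $v_L$ is bounded below, and it is either $C^2$ or tends to $+\infty$ at its only singularity. Conservation of energy therefore confines each solution to a compact set on which the vector field is $C^1$. The vector field is divergence free, so the flow preserves Lebesgue measure, and hence $P_L$.
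\end{proof}

Let $\mu=\sum\delta_{x_i}$. Comparing Laplacians, we see that $v_L-g_L*\chi_R$ is the periodization of $v^R$ up to a constant. The gradients of these functions are odd, so a particle exerts no force on itself through its images. Thus
\begin{equation}\label{split}
F_i=F_i^R+\cE_R(x_i),\qquad \cE_R=-\nabla g_L*\chi_R*\mu ,
\end{equation}
where $F_i^R$ is computed for the periodic configuration in $\R^d$. In the same way,
\begin{equation}\label{vLsplit}
v_L=v_L*\kappa+u-L^{-d}\textstyle\int u\quad\text{on }\Lambda .
\end{equation}
We introduce the smooth density and field
$$
\vartheta_0=\vartheta*\chi,\qquad\rho=\vartheta_0*\mu,\qquad E=-\nabla g_L*\rho,\qquad\text{so that}\quad\dv E=\rho-1 .
$$
By \eqref{vLsplit}, $H$ differs by a constant from the nonnegative function
$\widetilde H=\frac12\int_\Lambda|E|^2+\sum_{i<j}u(x_i-x_j)$, and
\begin{equation}\label{force}
F_i=(\vartheta_0*E)(x_i)-\sum_{j\ne i}\nabla u(x_i-x_j).
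\end{equation}
Finally we set
$$
U_i=\sum_{j\ne i}u(x_i-x_j),\qquad G_i=\sum_{j\ne i}\gamma(x_i-x_j).
$$

Two elementary facts will be used several times. First, for a Schwartz function $h$ and $s>0$,
\begin{equation}\label{fourier}
L^{-d}\sum_{k\in\frac{2\pi}L\Z^d\setminus\{0\}}|h(sk)|\le C_hs^{-d},
\end{equation}
because there are at most $C(L\lambda)^d$ such $k$ with $|k|\le\lambda$. Second, for a $C^1$ map $Z:\Lambda^N\to\R^d$,
\begin{equation}\label{ibp}
\beta\,\EE[Z\cdot F_i]=-\EE[\dv_{x_i}Z].
\end{equation}
This is an integration by parts in $x_i$. For point charges the singularities produce no boundary term, since $e^{-\beta H}$ is bounded, its gradient is integrable, and $d\ge2$.

\begin{proposition}\label{local}
For every unit cube $Q$ and every $k\ge1$,
$$
\EE\sum_{x_i\in Q}\big(e^{\beta U_i}+G_i^2+|F_i|^2\big)\le C,\qquad \EE\,\mu(Q)^k\le C_k .
$$
\end{proposition}
\begin{proof}
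By translation invariance, the first expectation equals $\EE(e^{\beta U_1}+G_1^2+|F_1|^2)$. Fix $x_2,\dots,x_N$, and let $\varphi(x)$, $U(x)$, $G(x)$ be the sums over $j\geq2$ of $v_L$, $u$, $\gamma$ evaluated at $x-x_j$. The conditional density of $x_1$ is proportional to $e^{-\beta\varphi}$. By \eqref{vLsplit}, $\varphi\ge\varphi*\kappa+U-\int u$. Jensen's inequality then gives
$$
e^{-\beta\varphi}\le Ce^{-\beta U}\,(e^{-\beta\varphi}*\kappa).
$$
Therefore, for any function $h\ge0$, which may depend on $x_2,\dots,x_N$,
\begin{equation}\label{average}
\EE\,h(x_1)\le C\,\EE\big[\kappa*(he^{-\beta U})\big](x_1).
\end{equation}
The choice $h=e^{\beta U}$ gives $\EE e^{\beta U_1}\le C$. If $Q'$ is a cube of diameter at most one, then \eqref{u} implies
$\mu(Q')^k\le\sum_{x_i\in Q'}(1+CU_i)^{k-1}$. This proves the bound on the moments of $\mu(Q)$.

Next we take $h=G^2$. Let $n$ be the number of particles within distance $9a$ of $x_1$. For $|x-x_1|\le4a$, the Cauchy--Schwarz inequality and $u\ge0$ give
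$$
G(x)^2e^{-\beta U(x)}\le n\sum_{j\ge2}(\gamma^2e^{-\beta u})(x-x_j).
$$
The function $\gamma^2e^{-\beta u}$ is integrable. (For point charges in dimension two it is $O(|x|^{\beta/2\pi-2})$, and in the other cases it is bounded.) Hence $\EE G_1^2\le C\EE n^2$. Moreover $\EE n^2\le\EE\mu(B)^3\le C$ for a fixed ball $B$.

Finally let $Z=(\vartheta_0*E)(x_1)=-\sum_{j\ge2}\nabla(v_L*\kappa)(x_1-x_j)$. Then
$$
\dv_{x_1}Z=\sum_{j\ge2}(\eta*\kappa)(x_1-x_j)-(N-1)L^{-d}\ge-1,
$$
so $\beta\EE[Z\cdot F_1]\le1$ by \eqref{ibp}. Since $|F_1-Z|\le CG_1$, we obtain $\EE|Z|^2\le C$, and then $\EE|F_1|^2\le C$.
\end{proof}

\begin{lemma}\label{energy}
For every $x$, we have $\EE|E(x)|^2\le C$.
\end{lemma}
\begin{proof}
Place one particle uniformly in each unit cell of $\Lambda$, independently, and label the particles at random. Let $\EE'$ be the corresponding expectation. The entropy of this law relative to the uniform law on $\Lambda^N$ is $\log(N^N/N!)\le N$. Since relative entropies are nonnegative, the Gibbs variational principle gives
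$\beta\EE\widetilde H\le\beta\EE'\widetilde H+N$.

We have $\EE'\sum_{i<j}u(x_i-x_j)\le N\int u$. Under $\EE'$, the measure $\mu-1$ is a sum of $N$ independent centered measures, whose Fourier transforms are bounded by $C|k|$. By Plancherel's formula and \eqref{fourier},
$$
\EE'\int_\Lambda|E|^2\le CNL^{-d}\sum_{k\ne0}|\widehat{\vartheta_0}(k)|^2\le CN .
$$
Thus $\EE\int_\Lambda|E|^2\le CN$, and we conclude by translation invariance.
\end{proof}

\section{A screening estimate}\label{sec.screen}
We now show that the second term of \eqref{split} is small, uniformly in the volume.

\begin{proposition}\label{screen}
For every $R\ge1$,
$$
\EE\sup_{|x|\le R}|\cE_R(x)|\le CR^{-1/2}.
$$
\end{proposition}

The proof rests on the following pointwise inequality.

\begin{lemma}\label{stress}
For every configuration and every $C^1$ vector field $X$ on $\Lambda$,
$$
\Big|\sum_iX(x_i)\cdot F_i-\int_\Lambda X\cdot E\Big|\le C\|\nabla X\|_\infty\,\mathcal N,\qquad
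\mathcal N=\int_\Lambda(|E|^2+\rho^2)+\sum_iG_i .
$$
\end{lemma}
\begin{proof}
By \eqref{force},
$$
\sum_iX(x_i)\cdot F_i=\int_\Lambda E\cdot\vartheta_0*(X\mu)-\sum_{i<j}\nabla u(x_i-x_j)\cdot(X(x_i)-X(x_j)).
$$
The last sum is bounded by $C\|\nabla X\|_\infty\sum G_i$. We also have
$|\vartheta_0*(X\mu)-X\rho|\le C\|\nabla X\|_\infty\rho$. It remains to consider
$$
\int_\Lambda X\cdot E\,\rho=\int_\Lambda X\cdot E+\int_\Lambda X\cdot E\,\dv E .
$$
Since $E$ is a gradient, $E\dv E=\dv(E\otimes E-\frac12|E|^2\,\mathrm{Id})$. An integration by parts bounds the last integral by $C\|\nabla X\|_\infty\int_\Lambda|E|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{screen}]
Let $\psi\in C_c^\infty(\R^d)$ be real valued and let $\check\psi(x)=\psi(-x)$. We use a vector field which depends on the configuration:
$$
b=\psi_R*E,\qquad X=\check\psi_R*\frac b{\langle b\rangle}.
$$
Since $b/\langle b\rangle$ is bounded by one, we have $\|\nabla X\|_\infty\le C/R$ for every configuration. Moreover
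$\int_\Lambda X\cdot E=\int_\Lambda|b|^2/\langle b\rangle$.

The derivative of $b$ with respect to $x_i$ is a translate of $\nabla^2g_L*\vartheta_0*\psi_R$, which is $O(R^{-d})$ by \eqref{fourier}. Hence the divergence of $X(x_i)$ with respect to $x_i$, including the dependence of $X$ on $x_i$, is $O(1/R)$. By \eqref{ibp},
$$
\Big|\EE\sum_iX(x_i)\cdot F_i\Big|\le CN/R .
$$
Proposition~\ref{local} and Lemma~\ref{energy} give $\EE\mathcal N\le CN$. Lemma~\ref{stress} and translation invariance then yield
$\EE\,[|b(x)|^2/\langle b(x)\rangle]\le C/R$. For $0<\delta\le1$ we have $|b|\le\delta+2\delta^{-1}|b|^2/\langle b\rangle$. Taking $\delta=R^{-1/2}$, we get $\EE|b(x)|\le CR^{-1/2}$.

The function $g-g*\vartheta_0$ is integrable with compact support, and
$$
-\nabla g_L*\psi_R*\mu-b=-(\nabla\psi_R)*(g-g*\vartheta_0)*\mu .
$$
Since $\mu$ has intensity one, the right hand side is $O(1/R)$ in $L^1(P_L)$. Choosing $\psi=\partial^\alpha\chi$, we obtain
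$\EE|R^{|\alpha|}\partial^\alpha\cE_R(x)|\le C_\alpha R^{-1/2}$ for all $x$ and $\alpha$. The embedding $W^{d,1}\subset L^\infty$ on the unit ball, rescaled by $R$, completes the proof.
\end{proof}

\section{Compactness and uniqueness of tempered solutions}\label{sec.det}
The two statements of this section are deterministic.

\begin{proposition}\label{compact}
The set $\cS_K$ is compact. The maps $\pi_t$ and the time shifts are continuous on it.
\end{proposition}
\begin{proof}
Take a sequence in $\cS_K$ and fix $r,T$. By \eqref{Ta} and \eqref{conseq}, the curves with $|x_i(0)|\le r$ are bounded in number and uniformly bounded on $[-T,T]$. For each $R$, their forces $F_i^R$ are also uniformly bounded there. Indeed, a bounded number of particles contribute, and \eqref{Ta} keeps point charges apart. Thus \eqref{Tb} gives
$$
|p_i(t)-p_i(s)|\le C_R|t-s|+CR^{-1/4},\qquad|s|,|t|\le T,
$$
with $C$ independent of $R$. The curves are therefore equicontinuous, and a subsequence of motions converges.

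The left hand side of \eqref{Ta} is lower semicontinuous, so \eqref{Ta} holds in the limit. By \eqref{conseq}, the particles which visit a given bounded set during $[-T,T]$ start in a fixed bounded set. This gives the locally uniform convergence of each $F_i^R$, and also the continuity of $\pi_t$ and of the shifts. By lower semicontinuity of the total variation, the limit satisfies \eqref{Tb} with $|\dot p_i-F_i^R|\,dt$ replaced by the measure $|dp_i-F_i^Rdt|$. Letting $R\to\infty$, we see that $dp_i$ has no singular part. Hence the limit belongs to $\cS_K$.
\end{proof}

\begin{proposition}\label{unique}
Suppose that the charges are extended or that $d\ge4$. Then two tempered solutions with the same initial configuration are equal.
\end{proposition}
\begin{proof}
Let $(x_i)$ and $(y_i)$ be the positions in two elements of $\cS_K$, labelled so that the initial data agree. We work on $[-T,T]$, with constants depending on $K$ and $T$, and we take $R$ large.

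Set $w_R(x)=(\sigma+|x|)^{-d}\one_{|x|\le2aR}$. We first claim that
\begin{equation}\label{lip}
|\nabla v^R(x)-\nabla v^R(y)|\le C|x-y|\,(w_R(x)+w_R(y)).
\end{equation}
We may assume that $|x|\le|y|$ and $|x|\le2aR$. If $|x-y|\le\frac12(\sigma+|x|)$, we apply \eqref{vR} with $k=2$ on the segment $[x,y]$. Otherwise we apply it with $k=1$ to each term. This proves \eqref{lip}.

Next, for $|x_i(0)|\le R^2$ we have
\begin{equation}\label{log2}
\sum_{j\ne i}w_R(x_i(t)-x_j(t))\le C\log^2R,
\end{equation}
and the same bound holds for $y$. Indeed, by \eqref{conseq} each unit cube involved contains $O(\log R)$ particles, while $\sum\langle z\rangle^{-d}=O(\log R)$ when $z$ runs over the points of $\Z^d$ with $|z|\le CR$. This treats all the terms if $\sigma=1$, and the terms with $|x_i-x_j|\ge1$ if $\sigma=0$. In the latter case $d\ge4$, and by \eqref{Ta} the other terms satisfy
$$
\sum|x_i-x_j|^{-d}\le\Big(\sum|x_i-x_j|^{2-d}\Big)^{\frac d{d-2}}\le C(\log R)^{\frac d{d-2}}\le C\log^2R .
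$$

Suppose now that the positions and momenta of the two solutions agree at some time $t_0\in[-T,T]$. Set
$$
\delta_i(t)=|x_i(t)-y_i(t)|,\qquad D(t)=\sup_i\,e^{-|x_i(0)|/R}\delta_i(t).
$$
By \eqref{conseq}, $D$ is bounded, and the indices with $|x_i(0)|>R^2$ contribute at most $C/R$ to it. Let $|x_i(0)|\le R^2$. Every $j$ which contributes to $F_i^R$ in one of the two solutions satisfies $|x_j(0)|\le|x_i(0)|+CR$. Hence $\delta_i+\delta_j\le Ce^{|x_i(0)|/R}D$. By \eqref{lip} and \eqref{log2}, the two values of $F_i^R(t)$ differ by at most
$$
C(\log^2R)\,e^{|x_i(0)|/R}D(t).
$$
For both solutions, \eqref{Tb} gives
$$
\int_{-T}^T|\dot p_i-F_i^R|\,dt\le CR^{-1/4}\langle x_i(0)/R\rangle^{d+1}\le CR^{-1/4}e^{|x_i(0)|/R}.
$$
Integrating twice in time, we find for $t_0\le t\le T$
$$
D(t)\le CR^{-1/4}+C_0^2\log^2R\int_{t_0}^t(t-s)D(s)\,ds ,
$$
where $C_0$ depends only on $K$ and $T$. Iterating this inequality gives
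$$
D(t)\le CR^{-1/4}\cosh\big(C_0(t-t_0)\log R\big)\le CR^{-1/4+C_0(t-t_0)}.
$$
We fix $i$ and let $R\to\infty$. It follows that $\delta_i(t)=0$ for $0\le t-t_0\le1/(8C_0)$, so the momenta also agree on this interval. Starting from $t_0=0$, finitely many steps cover $[0,T]$. Negative times are treated in the same way.
\end{proof}

\section{Global existence for \eqref{newton} on a set of full $P$ measure}\label{sec.global}
Let $\PP_L$ be the law of the periodic motion given by \eqref{ode}, with initial data distributed according to $P_L$. The next statement turns the static estimates into bounds valid for all times.

\begin{proposition}\label{longtime}
The measures $\PP_L$ are carried by $\cS$, and $\inf_L\PP_L(\cS_K)\to1$ as $K\to\infty$.
\end{proposition}
\begin{proof}
Fix a nonnegative $\theta\in C_c^\infty(\R^d)$ with $\theta\ge1$ on $[0,1]^d$. For $z\in\Z^d$, set
$$
Y_i=|p_i|^2+U_i,\qquad A_z=\sum_i\theta(x_i-z)e^{\beta Y_i/4}.
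$$
Along a solution of \eqref{ode},
$$
A_z+|\dot A_z|\le C\sum_{|x_i-z|\le C}e^{\beta Y_i/4}\Big(1+|p_i|(1+|F_i|)+\sum_{j\ne i}\gamma(x_i-x_j)(|p_i|+|p_j|)\Big).
$$
We integrate first in the momenta, and then use the Cauchy--Schwarz inequality and Proposition~\ref{local}. This gives $\EE(A_z+|\dot A_z|)\le C$. By the invariance of $P_L$, for every $n\in\Z$,
$$
\EE\sup_{n\le t\le n+1}A_z(t)\le\EE A_z(n)+\int_n^{n+1}\EE|\dot A_z(t)|\,dt\le C .
$$
Consequently the random variable
$$
M_1=\sum_{n\in\Z}\sum_{z\in\Z^d}\langle n\rangle^{-2}\langle z\rangle^{-d-1}\sup_{n\le t\le n+1}A_z(t)
$$
satisfies $\EE M_1\le C$. For all $i$ and $t$ we have
$e^{\beta Y_i(t)/4}\le CM_1\langle t\rangle^2\langle x_i(t)\rangle^{d+1}$. In view of \eqref{u}, this gives \eqref{Ta} with $K=C\log(2+M_1)$.

We now consider
$$
M_2=\sum_{R=1,2,4,\dots}R^{1/4}\int_\R\langle t\rangle^{-2}\sup_{x\in\R^d}\frac{|\cE_R(t,x)|}{\langle x/R\rangle^{d+1}}\,dt .
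$$
Cover $\R^d$ by a lattice of balls of radius $R$. Proposition~\ref{screen} and the invariance of $P_L$ under translations and under the flow give $\EE M_2\le C\sum_RR^{-1/4}\le C$. By \eqref{split}, the bound \eqref{Tb} holds with $K=M_2$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Propositions~\ref{compact} and~\ref{longtime}, the family $(\PP_L)$ is tight, and so is $(P_L)$. Let $P=\lim P_{L_k}$, and let $\PP$ be a limit point of $(\PP_{L_k})$. Since $\cS_K$ is closed, $\PP(\cS_K)\ge\inf_L\PP_L(\cS_K)$, and thus $\PP(\cS)=1$. Since $\pi_0$ is continuous, the image of $\PP$ under $\pi_0$ is $P$. Therefore the $\sigma$-compact set
$$
\Sigma=\pi_0(\cS)=\bigcup_{K=1}^\infty\pi_0(\cS_K)
$$
has full $P$ measure. Every element of $\Sigma$ is the initial configuration of a tempered solution. The uniqueness statement is Proposition~\ref{unique}.
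\end{proof}

\section{Invariance of the measure $P$}\label{sec.inv}
\begin{theorem}\label{thm2}
Let $P=\lim P_{L_k}$ be an equilibrium state.
\begin{enumerate}
\item Every limit point $\PP$ of $(\PP_{L_k})$ is invariant under time shifts, and its image under $\pi_t$ is $P$ for every $t$.
\item Suppose that the charges are extended or that $d\ge4$. Then the maps $\Phi_t=\pi_t\circ\pi_0^{-1}$ form a group of Borel bijections of $\Sigma$, and $P(\Phi_t(A))=P(A)$ for every Borel set $A\subset\Sigma$.
\item Under the same assumption, let $\omega_k$ and $\omega$ be random configurations with laws $P_{L_k}$ and $P$, such that $\omega_k\to\omega$ in probability. Then the periodic motion starting from $\omega_k$ converges in probability to the tempered solution starting from $\omega$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $f$ be a bounded function on $\cS$ which is continuous on each $\cS_K$. Along a subsequence converging to $\PP$, we have
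\begin{equation}\label{limit}
\int f\,d\PP_{L_k}\longrightarrow\int f\,d\PP .
\end{equation}
To see this, extend $f|_{\cS_K}$ to a continuous function on all motions with the same bound. By Proposition~\ref{longtime}, this changes the integrals by a quantity which tends to zero as $K\to\infty$, uniformly in $k$. By Proposition~\ref{compact}, we may take for $f$ a bounded continuous function composed with a time shift or with $\pi_t$. Together with Proposition~\ref{liouville}, this proves (1).

Under the assumption of (2), $\pi_0$ is injective on $\cS$. Its inverse is continuous on each compact set $\pi_0(\cS_K)$, and hence is Borel on $\Sigma$. The group property follows from uniqueness and from the invariance of $\cS$ under time shifts. The measure $\PP$ is the image of $P$ under $\pi_0^{-1}$, so (1) shows that $\Phi_t$ preserves $P$.

For (3), consider the joint laws of the two motions. They are tight. Every limit point is carried by pairs of tempered solutions with the same initial configuration, that is, by the diagonal. Hence the distance between the two motions tends to zero in probability.
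\end{proof}

Since \eqref{ode} does not involve $m$, part (3) shows that, up to null sets, the flow does not depend on the cut-off used in \eqref{newton}.

\section{Plasma oscillations}
In this section the charges are arbitrary and $d\ge2$. In our units the plasma frequency is one. For $X\in C_c^\infty(\R^d;\R^d)$ and $R\ge1$, define the rescaled current
$$
J_t^R(X)=R^{-d/2}\sum_ip_i(t)\cdot X(x_i(t)/R).
$$
Let $\Pi$ be the orthogonal projection of $L^2(\R^d;\R^d)$ onto gradient fields.

\begin{theorem}\label{thm3}
Let $\PP$ be as in Theorem~\ref{thm2}. For all $X,Y\in C_c^\infty(\R^d;\R^d)$ and $t\in\R$,
$$
\lim_{R\to\infty}\int J_t^R(X)J_0^R(Y)\,d\PP=\frac1\beta\int_{\R^d}\big(\cos t\;\Pi X+(X-\Pi X)\big)\cdot Y .
$$
\end{theorem}

We first work on the torus. Set $\nu=\mu-dx$.

\begin{lemma}\label{fluct}
For every ball $B\subset\R^d$ of radius $s\ge1$, there is a random variable $\Theta_B$ with $\EE\Theta_B^4\le C$ such that, for all $h\in C^1_c(B)$,
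$$
\Big|\int h\,d\nu\Big|\le s^{d-1/4}\big(\|h\|_\infty+s\|\nabla h\|_\infty\big)\Theta_B .
$$
\end{lemma}
\begin{proof}
Assume that $\|h\|_\infty+s\|\nabla h\|_\infty\le1$. Let $B'$ be the concentric ball of radius $s+3a$, and set
$$
W=s^{-d}\Big(\mu(B')+\int_B|E|\Big),\qquad W'=1+s^{-d}\mu(B').
$$
Clearly $|\int h\,d\nu|\le Cs^dW'$. On the other hand, $\dv E=\rho-1$ gives
$$
\Big|\int h\,d\nu\Big|=\Big|\int(h-\vartheta_0*h)\,d\mu-\int\nabla h\cdot E\Big|\le Cs^{d-1}W.
$$
We may therefore take $\Theta_B=CW^{1/4}(W')^{3/4}$. By Proposition~\ref{local} and Lemma~\ref{energy}, $W$ is bounded in $L^2(P_L)$ and $W'$ is bounded in $L^6(P_L)$.
\end{proof}

\begin{proposition}\label{osc}
Let $X=\nabla f$ with $f\in C_c^\infty(\R^d)$ and $\varepsilon=1$, or let $X\in C_c^\infty$ be divergence free and $\varepsilon=0$. There is $C$ such that, for $R\geq1$ and $L\ge CR$, the solutions of \eqref{ode} satisfy
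$$
\Big\|\Big(\frac{d^2}{dt^2}+\varepsilon\Big)J^R_t(X)\Big\|_{L^2(P_L)}\le CR^{-1/5}.
$$
\end{proposition}
\begin{proof}
By invariance we may take $t=0$. Let $Z=X(\cdot/R)$, seen as a vector field on $\Lambda$. Differentiating twice, we find that $(\frac{d^2}{dt^2}+\varepsilon)J^R_t(X)=R^{-d/2}\sum_i\xi_i$, where
\begin{gather*}
\xi_i=p_i\cdot(p_i\cdot\nabla)^2Z+2F_i\cdot(p_i\cdot\nabla)Z+p_i\cdot(F_i\cdot\nabla)Z-p_i\cdot(B_i-\varepsilon Z),\\
B_i=\sum_{j\ne i}\nabla^2v_L(x_i-x_j)\big(Z(x_i)-Z(x_j)\big).
\end{gather*}
In the first line $Z$ and its derivatives are evaluated at $x_i$. Each $\xi_i$ is odd in $p_i$ and involves no other momentum, so the $\xi_i$ are orthogonal in $L^2(P_L)$. By Proposition~\ref{local}, the first three terms contribute $O(R^{d-2})$ to $\EE\sum\xi_i^2$. It remains to prove that
\begin{equation}\label{goal}
\EE\sum_i|B_i-\varepsilon Z(x_i)|^2\le CR^{d-2/5}.
\end{equation}
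Set $r=R^{4/5}$ and $k_s=\nabla^2g_L*\chi_s$. We write $\nabla^2v_L=\nabla^2v^r+k_r$, and accordingly $B_i=B_i'+B''(x_i)$. Let $Q_z=z+[0,1)^d$ be the unit cells of $\Lambda$, where the integer point $z$ is taken in $[-L/2,L/2)^d$.

The term $B_i'$ vanishes unless $|x_i|\le CR$. If $x_i\in Q_z$, then \eqref{vR} gives
$$
|B_i'|\le\frac CR\Big(G_i+\sum_{|z'|\le Cr}\langle z'\rangle^{1-d}\mu(Q_{z+z'})\Big).
$$
The last sum is $O(r)$ in $L^4(P_L)$. Hence $\EE\sum|B_i'|^2\le CR^d(r/R)^2$.

In $B''$ we write $\mu=dx+\nu$. The kernel $k_r$ has mean zero, and $-\nabla^2g_L*Z=\varepsilon Z$. Thus
$$
B''(x)=\varepsilon\chi_r*Z(x)+\mathcal R(x),\qquad
\mathcal R(x)=\int_\Lambda k_r(x-y)(Z(x)-Z(y))\,\nu(dy).
$$
The function $\chi_r*Z-Z$ is $O(r/R)$ and is supported in $\{|x|\le CR\}$. It also contributes $O(R^d(r/R)^2)$ to \eqref{goal}.

To estimate $\mathcal R$, we use the uniformly convergent expansion
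$$
k_r=\sum_{s=r,2r,4r,\dots}(k_s-k_{2s}).
$$
The kernel $k_s-k_{2s}$ is the periodization of $\Psi_s$, where $\Psi=\nabla^2g*(\chi-\chi_2)$ is smooth and supported in $\{|x|\le4a\}$. By \eqref{fourier}, this kernel is $O(s^{-d})$ and its gradient is $O(s^{-d-1})$, also when $s>L$.

Let $x\in Q_z$. By Lemma~\ref{fluct}, $|Z(x)(\Psi_s*\nu)(x)|\le C|Z(x)|s^{-1/4}\Theta_B$, with a ball $B$ depending only on $z$ and $s$. The function $y\mapsto(k_s-k_{2s})(x-y)Z(y)$ on $\Lambda$ vanishes unless $|z|\le C\max(s,R)$. It is supported in a ball $B$ of radius $C\min(s,R)$ which again depends only on $z$ and $s$. By Lemma~\ref{fluct}, its integral against $\nu$ is at most $Cs^{-d}\min(s,R)^{d-1/4}\Theta_B$. Summing over $s$, we obtain
$$
\big\|\sup_{Q_z}|\mathcal R|\big\|_{L^4(P_L)}\le Cr^{-1/4}\langle z/R\rangle^{-d}.
$$
By the Cauchy--Schwarz inequality in each cell, $\EE\sum|\mathcal R(x_i)|^2\le CR^dr^{-1/2}$. Since $(r/R)^2=r^{-1/2}=R^{-2/5}$, this proves \eqref{goal}.
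\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $X$ be as in Proposition~\ref{osc}, let $L\geq CR$, and set $c(t)=\EE[J_t^R(X)J_0^R(Y)]$. Since the momenta are independent gaussians, $c(0)=\beta^{-1}\int X\cdot Y$. The derivative of $J_t^R(X)$ at $t=0$ is even in the momenta, so $c'(0)=0$. Proposition~\ref{osc} gives $|c''+\varepsilon c|\le CR^{-1/5}$. Hence
$$
\Big|c(t)-\beta^{-1}\cos(\varepsilon t)\int X\cdot Y\Big|\le Ct^2R^{-1/5}.
$$
For fixed $R$, the currents are continuous on each $\cS_K$. By invariance and Proposition~\ref{local}, their fourth moments are bounded uniformly in $L$. After truncating them, we may therefore use \eqref{limit} to transfer the last inequality to $\PP$. In the same way, $\int J_t^R(X)^2\,d\PP=\beta^{-1}\|X\|_{L^2}^2$ for every $X\in C_c^\infty$. The two types of fields in Proposition~\ref{osc} span a dense subspace of $L^2$, and the theorem follows.
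\end{proof}

\section{The two-component plasma}
We finally remove the background and give the particles charges $q_i=\pm1$. In \eqref{newton} and \eqref{ode}, the term of the pair $(i,j)$ is multiplied by $q_iq_j$. Configurations and motions now carry the charges as marks, and Definition~\ref{tempered} is unchanged. We take extended charges, since for $d\geq 3$ point charges of opposite signs make the partition function infinite.

For an activity $\zeta>0$, let $P_L$ be the neutral grand canonical measure. The momenta are gaussian as before, and the positions of $n$ charges of each sign have the weight
$$
\frac{\zeta^{2n}}{(n!)^2}\exp\Big(-\frac\beta2\iint v_L(x-y)\,\mu_q(dx)\mu_q(dy)\Big),\qquad\mu_q=\sum_iq_i\delta_{x_i}.
$$

\begin{theorem}\label{thm4}
Theorems~\ref{thm1} and~\ref{thm2}, including uniqueness, hold for this system for all $d\ge2$, $\beta>0$ and $\zeta>0$.
\end{theorem}
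\begin{proof}
Proposition~\ref{liouville} holds for each $n$. Identity \eqref{split} becomes $F_i=F_i^R+q_i\cE_R(x_i)$, with $\cE_R=-\nabla g_L*\chi_R*\mu_q$. The signs play no role in Sections~\ref{sec.det}--\ref{sec.inv}. It therefore suffices to prove Propositions~\ref{local} and~\ref{screen} for the new measure, with $\mu$, $U_i$ and $G_i$ defined as before. We use the sine-Gordon representation, as in \cite{FP}.

Let $\phi$ be the centered gaussian field on $\Lambda$ with covariance $\beta v_L$, and let $\alpha$ be an independent uniform angle. The Boltzmann factor, multiplied by the indicator of neutrality, is the mean of $\exp(i\int(\phi+\alpha)\,d\mu_q)$. Summing over all configurations, we find that the partition function is the mean of the positive quantity $\exp(2\zeta\int_\Lambda\cos(\phi+\alpha))$. Let $[\,\cdot\,]$ be the expectation for the law of $(\phi,\alpha)$ weighted by this quantity.

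The $k$-point correlation functions are $\zeta^k[\exp(i\sum_{l\le k}q_l(\phi(y_l)+\alpha))]$, so they are bounded by $\zeta^k$. For a ball $B\subset\Lambda$ and $\lambda>0$, this gives
\begin{equation}\label{poisson}
\EE e^{\lambda\mu(B)}\le\exp\big(2\zeta|B|(e^\lambda-1)\big).
\end{equation}
Next, let $f$ be a smooth real function on $\Lambda$, and set $S=\int(v_L*f)\,d\mu_q$. The same computation with $\mu_q+f$ in the Boltzmann factor gives
$$
\EE e^{-\beta S}=e^{\frac\beta2\int f\,v_L*f}\,\big[e^{i\int f\phi}\big]\le e^{\frac\beta2\int f\,v_L*f}.
$$
Applying this to all real multiples of $f$, we get $\|S\|^2_{L^4(P_L)}\le C\int f\,v_L*f$. We take for $f$ a derivative of $\chi_R$ and use \eqref{fourier}. For every $k\geq 0$, it follows that
$$
\big\|R^{k}\nabla^{k+1}(v_L*\chi_R*\mu_q)(x)\big\|_{L^4(P_L)}\le C_kR^{-d/2}.
$$
The function $g-v$ is integrable with compact support. By \eqref{poisson}, replacing $v_L$ by $g_L$ in the last expression changes it by $O(1/R)$. The Sobolev embedding now gives
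$$
\big\|\sup_{|x|\le R}|\cE_R(x)|\big\|_{L^4(P_L)}\le C/R,
$$
which implies Proposition~\ref{screen}. For $x_i\in Q$, the quantities $U_i$, $G_i$ and $|F_i^1|$ are bounded by $C\mu(B)$, where $B$ is a ball of fixed radius. Proposition~\ref{local} then follows from \eqref{poisson} and from the last estimate with $R=1$.
\end{proof}

\end{document}
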